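\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ind}{\mathbf{1}}

\title{Mean Field and Euclidean Matching Problems\\ Agree to All Orders in $1/d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Minimum matching is one of the few frustrated and disordered systems whose
mean field theory is solved, and so it is a good place to ask how fast mean
field theory becomes exact as the dimension $d$ grows. Houdayer, Boutet de
Monvel and Martin concluded from simulations that the ground state energies of
the Euclidean and random-link models differ at relative order $1/d^2$. We prove
that the relative difference is exponentially small, at most $O(e^{-d/23})$,
for both simple and bipartite matching. There is thus no Euclidean correction
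at order $1/d^2$, or at any other order. We also prove that the Euclidean
constants have a complete asymptotic series in $1/d$, and we give it through
second order. Only the leading term had been established before. The same
results hold for the traveling salesman problem. The proof interpolates between
the two ensembles one point at a time, and controls long loops through a sum
rule for the response of the ground state.
\end{abstract}

\section{Introduction}

\subsection{Background}
For most disordered systems, the size of the first correction to mean field
theory in high dimension is unknown. Matching problems are a favorable case,
because the mean field side of the comparison is well understood. M\'ezard and
Parisi solved the model with independent link lengths by the replica and cavity
methods \cite{MP85,MP86}. Their predictions were later proven by Aldous
\cite{Aldous} for $d=1$ and by W\"astlund \cite{W12} for $d\geq1$, where $d$ is
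the dimension that the length distribution imitates.

Much less is known when the lengths are distances between random points in
$d$-dimensional space. The effect of triangles was computed with replicas in
\cite{MP88}, and that of all polygons by Lucibello, Parisi and Sicuro
\cite{LPS}. Houdayer, Boutet de Monvel and Martin (HBM) \cite{HBM}, extending
\cite{BM97}, compared the two ensembles numerically for $d\leq10$ and found a
relative error $O(1/d^2)$. They also argued that this order is attained. Since
a loop of any fixed size contributes an amount exponentially small in $d$, they
attributed the $1/d^2$ term to loops of unbounded size. An $O(1/d^2)$ error was
likewise conjectured for the traveling salesman problem by Cerf {\em et al.}\
\cite{Cerf}. To our knowledge, the rigorous results
\cite{BvR,Talagrand,Rhee} identify only the leading term at large $d$, and the
existence of a $1/d$ series, stated as a conjecture in \cite{BM02}, has
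remained open.

In this article we prove that: (i) the relative error of the random-link
approximation is exponentially small in $d$, so that the $O(1/d^2)$ bound of
HBM is true but the $1/d^2$ term they proposed is absent; (ii) the Euclidean
constants have asymptotic series to all orders in $1/d$, with coefficients
given by the mean field equations; (iii) both statements extend to the
traveling salesman problem.

\subsection{The models}
\label{SectModels}
Given lengths $l_{ij}=l_{ji}$ between $N$ points, the minimum matching problem
(MMP) asks for a pairing of the points of least total length. In the bipartite
version (MBMP) there are $N$ points of each of two colors, and each pair must
contain both colors. The traveling salesman problem (TSP) asks for the shortest
closed tour through $N$ points. We write $b$ for the number of links at each
point of a solution: $b=1$ for the two matching problems and $b=2$ for the TSP.

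In the Euclidean ensemble the points are independent and uniform in the unit
hypercube. In the random-link ensemble the $l_{ij}$ are independent, with
$P(l_{ij}<r)\sim B_dr^d$ at small $r$, where $B_d$ is the volume of the unit
ball. As in \cite{HBM}, $\beta^E(d)$ and $\beta^{RL}(d)$ denote the limits of
the optimal length divided by $N^{1-1/d}$.

We shall multiply all lengths by $R=(NB_d)^{1/d}$. A point then has on average
$r^d$ possible partners within distance $r$. Let $n$ be the total number of
points ($2N$ for the MBMP, $N$ otherwise) and $\cE$ the limiting optimal length
per point. In either ensemble,
\begin{equation}
\cE_{MM}=B_d^{1/d}\beta_{MM},\qquad
\cE_{MBM}=\tfrac12B_d^{1/d}\beta_{MBM},\qquad
\cE_{TSP}=B_d^{1/d}\beta_{TSP}.
\end{equation}

We also use the {\em diluted} problems of W\"astlund \cite{W12,W09}. A
configuration $\cM$ is any set of allowed links with at most $b$ links at each
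point. We call $b$ the capacity of the point, and each unused unit of capacity
a vacancy. If $\cM$ has $U$ vacancies, its energy is
\begin{equation}
\label{EqH}
H_\theta(\cM)=\sum_{ij\in\cM}l_{ij}+\frac\theta2\,U ,
\end{equation}
and $L_\theta$ denotes the minimum of $H_\theta$. Links of length $\theta$ or
more never lower the energy and can be discarded.

Throughout, $d$ is large and $C$ denotes an absolute constant whose value may
change. We write $A\lesssim A'$ if $A\leq d^CA'$ for all large $d$ and all $n$
large enough given $d$. The symbol $o(1)$ refers to $n\to\infty$ at fixed $d$.
Our small parameter is
\begin{equation}
\eta=(16/27)^{d/12}.
\end{equation}

\subsection{Outline}
Section~\ref{SectRL} concerns the random-link models. We first recall their
solution and then give their behavior at large $d$. Section~\ref{SectE}
concerns the Euclidean models. There we state the main theorem and its
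consequences, and explain why long loops do not produce a power law.
Section~\ref{SectDisc} discusses what remains open.

The proofs are in the appendices. Appendix~\ref{AppA} analyzes the mean field
equation. Appendix~\ref{AppB}, which contains the main argument, compares the
diluted problems in the two ensembles. Appendix~\ref{AppC} removes the dilution
in the Euclidean ensemble.

\section{Random-link models}
\label{SectRL}

\subsection{The large $N$ limit}
We rely on the following theorem of W\"astlund, which confirms the cavity
predictions of \cite{MP86,KM}. The case $b=1$ is in \cite{W12}, and the case
$b=2$ is in section~3 of the longer version \cite{W09}. Let
$F_1(\lambda)=e^{-\lambda}$ and $F_2(\lambda)=(1+\lambda)e^{-\lambda}$.

{\em Take the complete graph on $n$ points with independent lengths,
$P(l_{ij}<r)=1-e^{-r^d/n}$, where $d\geq1$. For each $\theta>0$ there is a
random variable $g\in[-\theta/2,\theta/2]$ satisfying
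\begin{equation}
\label{EqCavity}
P(g\geq t)=F_b(G(t)),\qquad G(t)=\E(t+g)_+^d,\qquad |t|\leq\theta/2,
\end{equation}
such that a link of length $l$ belongs to the diluted ground state with
limiting probability $P(g+g'>l)$, where $g'$ is an independent copy of $g$. The
mean number of vacancies and the mean energy per point converge to
\begin{equation}
\label{EqEnergy}
q_\theta=b-\E(g+g')_+^d,\qquad
\cE_\theta^{RL}=\frac{d}{2(d+1)}\E(g+g')_+^{d+1}+\frac\theta2q_\theta .
\end{equation}
As $\theta\to\infty$, the first term of $\cE^{RL}_\theta$ tends to
$\cE^{RL}_{MM}$ if $b=1$, and to $\cE^{RL}_{TSP}$ if $b=2$.}

The bipartite random-link constant is $\beta^{RL}_{MBM}=2\beta^{RL}_{MM}$
\cite{MP85,W09}, that is, $\cE^{RL}_{MBM}=\cE^{RL}_{MM}$. We shall compare both
Euclidean matching problems directly with the random-link MMP.

\subsection{The large $d$ limit}
We need two consequences of equation~\ref{EqCavity}, both proven in
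Appendix~\ref{AppA}. The first is that the dilution has almost no effect once
the mean number $\theta^d$ of available links at a point is a modest power of
$d$. {\em If $\theta^d\geq d^3$, then}
\begin{equation}
\label{EqTail}
0\leq\cE^{RL}-\cE^{RL}_\theta\leq Ce^{-d}.
\end{equation}

The second is the existence of a $1/d$ series. {\em There are numbers $a_k$,
depending only on $b$, such that for every $K$
\begin{equation}
\label{EqSeries}
\cE^{RL}=\frac b2\left[1+\sum_{k=1}^K\frac{a_k}{d^k}+O(d^{-K-1})\right].
\end{equation}
With $\gamma$ denoting Euler's constant, the first two are}
\begin{equation}
\label{EqCoeffs}
\begin{aligned}
b=1:&\quad a_1=1-2\gamma, & a_2&=\frac{a_1^2}2+\frac{\pi^2}6-\frac12,\\
b=2:&\quad a_1=2-2\gamma-\ln2, & a_2&=\frac{a_1^2}2+\frac{\pi^2}6-\frac34.
\end{aligned}
\end{equation}
Low orders of these random-link series were obtained formally in
\cite{HBM,Cerf}. What we add here is control of the remainder at every order.

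\section{Euclidean models}
\label{SectE}

\subsection{The large $N$ limit}
\label{SectELimit}
The constants $\beta^E_{MM}$ and $\beta^E_{TSP}$ exist by subadditivity
\cite{BHH,Steele}, and $\beta^E_{MBM}$ exists for $d\geq3$ \cite{HBM,BM02}. The
same works show that the mean optimal length has the same asymptotics when the
number of points of each color is a Poisson variable of mean $N$. In that case
the odd point of the MMP, or the surplus of one color in the MBMP, is left
unmatched at no cost. We use this Poisson form from now on.

At large $d$, Bertsimas and van Ryzin \cite{BvR} showed that
$\beta^E_{MM}\sim\frac12\sqrt{d/2\pi e}$. Talagrand \cite{Talagrand} proved
that $\beta^E_{MBM}=\sqrt{d/2\pi e}\,[1+O(\ln d/d)]$, and Rhee \cite{Rhee}
obtained the same leading behavior for the TSP.

\subsection{Accuracy of the random-link approximation}
Our main result is the following theorem.

{\em There is an absolute constant $C$ such that, for each of the MMP, the MBMP
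and the TSP, and for all sufficiently large $d$,}
\begin{equation}
\label{EqMain}
\left|\frac{\beta^E(d)}{\beta^{RL}(d)}-1\right|
\leq d^C\left(\frac{16}{27}\right)^{d/12}=O(e^{-d/23}).
\end{equation}

It follows that equations~\ref{EqSeries} and~\ref{EqCoeffs} hold, to every
order, with $\cE^E$ in place of $\cE^{RL}$. In terms of the nearest neighbor
length $D_1(d)=(1/d)!\,B_d^{-1/d}$ used by HBM, this gives
\begin{equation}
\beta^E_{MM}(d)=\frac{D_1(d)}2\left[1+\frac{1-\gamma}d+
\frac{\pi^2/12+\gamma^2/2-\gamma}{d^2}+O(d^{-3})\right].
\end{equation}
The $1/d$ term is the one they predicted. The $1/d^2$ term is the one they
found for the random-link model and expected to be modified in Euclidean space.
For the bipartite problem we obtain
\begin{equation}
\beta^E_{MBM}(d)=2\beta^E_{MM}(d)\left[1+O(e^{-d/23})\right],
\end{equation}
and in particular the series conjectured in \cite{BM02} exists, once the factor
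$B_d^{-1/d}$ is taken out. For the TSP, with $a_1=2-2\gamma-\ln2$,
\begin{equation}
\beta^E_{TSP}(d)=B_d^{-1/d}\left[1+\frac{a_1}d+
\frac{a_1^2/2+\pi^2/6-3/4}{d^2}+O(d^{-3})\right],
\end{equation}
which proves and sharpens the conjecture of \cite{Cerf}.

The central step is the corresponding statement for the diluted problems, proven
in Appendix~\ref{AppB}. {\em Let $L_\theta$ be the diluted ground state energy
of any of the three Euclidean problems, with periodic boundary conditions. If
$1\leq\theta^d\leq d^4$, then}
\begin{equation}
\label{EqCompare}
\left|\E L_\theta/n-\cE^{RL}_\theta\right|\lesssim\eta .
\end{equation}
In Appendix~\ref{AppC} we deduce from equations~\ref{EqTail}
and~\ref{EqCompare} that $|\cE^E-\cE^{RL}|\lesssim\eta$. Since
$\cE^{RL}\to b/2$, this is equation~\ref{EqMain}.

\subsection{The role of long loops}
The graph of short links becomes locally tree-like as $d$ grows, a fact
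exploited for spanning trees by Penrose \cite{Penrose}. For matchings this is
not enough to give equation~\ref{EqMain}. Adding one point rearranges the
ground state along an alternating path which may be very long, and HBM were
right that an estimate for each fixed loop size does not settle the question.

However long the path is, it has only one other end. To make use of this, we
give a small fraction $\epsilon$ of the points a pendant link of random cost.
Such a link is occupied exactly when its cost is below the cavity field of its
point, so it acts as a probe of that field. Adding a point can switch at most
$b$ of the probes. Hence the mean change of the cavity fields, {\em summed over
the whole system}, is $O(1/\epsilon)$. This sum rule holds whatever loops are
present.

The geometry enters only at the next step. Given one neighbor of a point, a
second neighbor is spread over a region containing exponentially many points.
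The sum rule then forces the mean interaction between the two to be
exponentially small. This is the assumption on which the cavity method rests.
Finally we choose $\epsilon$ itself exponentially small, so that the probes
hardly affect the energy.

Several ingredients have precedents. Interpolation between disordered models is
familiar from Guerra and Toninelli \cite{GT}. Small random perturbations are a
known way of enforcing decorrelation \cite{Montanari}. Random vertex weights
appear in recent proofs of uniqueness for monomer-dimer ground states with
independent weights \cite{KR,KL}.

\section{Summary and Discussion}
\label{SectDisc}
We have shown that the Euclidean and random-link ground state energies of the
MMP, the MBMP and the TSP differ by an amount exponentially small in $d$. The
whole $1/d$ series of each Euclidean constant is therefore determined by the
mean field equation. For the energy density, this rules out the proposal of
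\cite{HBM} that arbitrarily large loops contribute at order $1/d^2$.

There is no conflict with the data of HBM. Our bound is asymptotic and gives no
information for $d\leq10$, and over that range a slow exponential is hard to
tell from a power. For instance, $d\,(3/4)^{d/2}$ stays between $2.37$ and
$2.56$ for $5\leq d\leq10$. An error proportional to $d^{-1}(3/4)^{d/2}$ would
thus look like $1/d^2$ in their table for the MMP.

Several questions remain. We have no lower bound on the error, and we do not
expect the rate in equation~\ref{EqMain} to be optimal. For the MMP a natural
guess is $(3/4)^{d/2}$, the rate at which triangles of short links disappear.
Our theorem removes the argument given in \cite{HBM} against convergence of the
expansion in link correlations, but it does not prove that this expansion
converges. Finally, we have treated only the energy, and not the distribution
of the link lengths in the ground state.

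\appendix

\section{Bounds and series for the random-link models}
\label{AppA}

\subsection{The effect of dilution}
We prove equation~\ref{EqTail}. Let $\Gamma_b$ be a sum of $b$ independent unit
exponentials, so that $P(\Gamma_b>\lambda)=F_b(\lambda)$, and put
$G_*=G(\theta/2)$. By equation~\ref{EqCavity}, $G(g)$ is distributed as
$\min(\Gamma_b,G_*)$. Hence
\[
q_\theta=b-\E\,G(g)=\int_{G_*}^\infty F_b(\lambda)\,d\lambda\leq bF_b(G_*).
\]

Let $t_0=e^{1/d}/2$. We have $G(t_0)\geq(2t_0)^dP(g\geq t_0)\geq
e^{1-G(t_0)}$, which forces $G(t_0)\geq1$. Also $G'\geq(d/\theta)G$, because
$t+g\leq\theta$. Therefore
\begin{equation}
\label{EqGrowth}
G(t)\geq e^{d(t-t_0)/\theta},\qquad t_0\leq t\leq\theta/2 .
\end{equation}
For $\theta^d\geq d^3$ and large $d$ this gives
$G_*\geq\exp\{\frac d2[1-(e/d^3)^{1/d}]\}\geq d^{3/2}/2$, and so
$q_\theta\leq e^{-d}$.

For very large $\theta$ we use instead
$G_*\geq\theta^dP(g=\theta/2)=\theta^dF_b(G_*)$. Together with
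$\lambda F_b(\lambda)\leq b$ this yields $F_b(G_*)^2\leq b\theta^{-d}$, so
$q_\theta\leq3\theta^{-d/2}$. In particular $\cE^{RL}_\theta\to\cE^{RL}$ as
$\theta\to\infty$. By equation~\ref{EqH}, $\cE_\theta^{RL}$ is concave in
$\theta$ with derivative $q_\theta/2$ almost everywhere. Thus
$\cE^{RL}-\cE_\theta^{RL}=\frac12\int_\theta^\infty q_s\,ds$. Using the first
bound on $q_s$ for $s\leq e^2$ and the second for $s>e^2$ gives
equation~\ref{EqTail}.

\subsection{The $1/d$ series}
Fix $\theta^d=d^3$ and set $\xi=d(g-\frac12)$, so that
$\xi\leq x_*=d(\theta-1)/2$. Note that $e^{x_*}\geq d^{3/2}$. With
$\phi(s)=(1+s/d)_+^d\leq e^s$, equation~\ref{EqCavity} becomes
\[
P(\xi\geq x)=F_b(\lambda(x)),\qquad\lambda(x)=\E\,\phi(x+\xi),\qquad x\leq x_* .
\]
Equation~\ref{EqGrowth} gives $\lambda(x)\geq e^{(x-1)/2}$ for
$1\leq x\leq x_*$. So for each $j$, $\E|\xi|^je^\xi$ is bounded uniformly in
$d$. Put $M_j=\E\,\xi^je^\xi$. From $1\leq\lambda(1)\leq eM_0$ we also get
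$M_0\geq1/e$.

There are polynomials $P_k$ of degree $2k$, with $P_1(s)=-s^2/2$, such that for
all real $s$
\begin{equation}
\label{EqPhi}
\phi(s)=e^s\left[1+\sum_{k=1}^K\frac{P_k(s)}{d^k}
+O\left(\frac{(1+s^2)^{K+1}}{d^{K+1}}\right)\right].
\end{equation}
This is Taylor's formula when $1+s^2\leq d/4$. Otherwise the error term
dominates all the other terms, and the formula follows from
$0\leq\phi(s)\leq e^s$. Averaging, we find that $e^{-x}\lambda(x)$ equals $M_0$
plus an expansion of the same form. Its term of order $k$ is a polynomial in
$x$ with coefficients linear in $M_0,\ldots,M_{2k}$.

Insert this in $M_j=\int_{-\infty}^{x_*}(x^je^x)'F_b(\lambda(x))\,dx$ and expand
$F_b$ about $M_0e^x\geq\lambda(x)$. The derivatives of $F_b$ at intermediate
points are $O(e^{-\lambda(x)/2})$, so the remainders are integrable uniformly
in $d$. In the explicit terms, replacing $x_*$ by $+\infty$ costs less than any
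power of $1/d$. We obtain
\begin{equation}
M_j=T_{j0}(M_0)+\sum_{k=1}^Kd^{-k}\,T_{jk}(M_0,\ldots,M_{2k})+O(d^{-K-1}),
\end{equation}
where the $T_{jk}$ are independent of $d$ and smooth for $M_0>0$, and
$T_{00}(M_0)=b/M_0$.

We now argue by induction on $K$. Suppose that every $M_j$ has an expansion
with remainder $O(d^{-K})$, which for $K=0$ is just boundedness. Then
$M_0-b/M_0$ has one with remainder $O(d^{-K-1})$. The map $M\mapsto M-b/M$ is a
diffeomorphism of $(0,\infty)$ onto the real line, so the same is true of
$M_0$, and then of every $M_j$.

With $S=\xi+\xi'$ a sum of two independent copies, equations~\ref{EqEnergy}
and~\ref{EqTail} and the bound $q_\theta\leq e^{-d}$ give
\begin{equation}
\label{EqES}
\cE^{RL}=\frac d{2(d+1)}\left[b+\frac1d\E\,S\phi(S)\right]+O(e^{-d}).
\end{equation}
By equation~\ref{EqPhi}, each order of $\E\,S\phi(S)$ is a polynomial in the
$M_j$. This proves equation~\ref{EqSeries}.

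To find the coefficients, let $Y=\ln\Gamma_{b+1}-\frac12\ln b$, with mean $m$
and variance $v$. At leading order $M_0=\sqrt b$ and $M_j=\sqrt b\,\E Y^j$.
Write $M_0=\sqrt b\,(1+c/d+\cdots)$. Then
$\lambda(x)=\sqrt b\,e^x[1+h(x)/d+\cdots]$, where
$h(x)=c-\frac12[(x+m)^2+v]$, and
\[
M_j=\sqrt b\left\{\E Y^j-\frac1d\E\left[(Y^j+jY^{j-1})h(Y)\right]\right\}
+O(d^{-2}).
\]
The case $j=0$ reads $c=-\E h(Y)$, so $c=m^2+v/2$. Since
$\E(Y+Y')^3=4\E[Y(c-h(Y))]$ for an independent copy $Y'$, we get
\[
\E\,S\phi(S)=2M_0M_1-\frac b{2d}\E(Y+Y')^3+O(d^{-2})
=2b\left(m+\frac cd\right)+O(d^{-2}).
\]
Equation~\ref{EqES} now gives $a_1=2m-1$ and $a_2=(a_1^2+1)/2+v$. For $b=1$ we
have $m=1-\gamma$ and $v=\pi^2/6-1$. For $b=2$ we have
$m=\frac32-\gamma-\frac12\ln2$ and $v=\pi^2/6-\frac54$. This is
equation~\ref{EqCoeffs}.

\section{Comparison of the diluted models}
\label{AppB}
We prove equation~\ref{EqCompare}. Here $\theta$ is fixed, with
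$1\leq\Delta=\theta^d\leq d^4$ and hence $\theta\leq2$, and we write $L$ for
$L_\theta$.

\subsection{An interpolating ensemble}
Let $\mathbb T$ be the torus of side $R$, and $l(v)$ the distance from $v$ to
the origin. For the MBMP, let $\mathbb T$ be instead the product of this torus
with the color group $\mathbb Z_2$, and set $l(v)=\infty$ when the color
component of $v$ is zero. Integrals, norms and convolutions on the group
$\mathbb T$ refer to the uniform measure of total mass $n$. In every case the
set $\{l(v)<r\}$ has measure $r^d$ for $r<R/2$.

Let $\chi(v)=\ind\{l(v)<\theta\}$ and $\kappa=\|\chi*\chi\|_2$. The
intersection of two balls of radius $\theta$ whose centers are $s\theta$ apart
lies in a ball of radius $\theta(1-s^2/4)^{1/2}$. The maximum of $s(1-s^2/4)$
on $[0,2]$ is $(16/27)^{1/2}$. Therefore
\begin{equation}
\label{EqKappa}
\kappa^2\leq d\,\Delta^3\int_0^2s^{d-1}(1-s^2/4)^d\,ds
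\leq3d\,\Delta^3(16/27)^{d/2},\qquad\text{so}\quad\kappa\lesssim\eta^3 .
\end{equation}
This is the only property of high dimensional space used in this appendix.

Fix $u\in[0,1]$ and $\epsilon\in(0,1)$. Let $V$ be a set of points whose number
is Poisson with mean $n$. Each point $i$ receives, independently:
\begin{itemize}
\item a uniform position $X_i\in\mathbb T$;
\item a type $\tau_i$, equal to RL with probability $u$ and to E otherwise;
\item a number $p_i$, uniform in $[-\theta/2,\theta/2]$;
\item with probability $\epsilon$, a {\em pendant link}. If occupied, this link
uses one unit of the capacity of $i$, costs $p_i$, and involves no other point.
\end{itemize}
Each pair also receives an independent variable $l'_{ij}$ distributed as
$l(X_1)$. We set $l_{ij}=l(X_i-X_j)$ if both points have type E, and
$l_{ij}=l'_{ij}$ otherwise. Apart from the pendant links, $u=0$ is the
Euclidean ensemble and $u=1$ is a random-link ensemble. All estimates below are
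uniform in $u$.

Almost surely, distinct configurations of links shorter than $\theta$ have
distinct energies, so all ground states are unique. This is clear if the two
configurations differ by a pendant link or a link of length $l'_{ij}$.
Otherwise, as a function of a suitable $X_i$, the energy difference is
piecewise a constant plus a non-empty signed sum of distances to distinct
points of $\mathbb R^d$. Such a function is analytic away from those points and
is not constant, so it vanishes only on a null set.

The letters $x,y,z$ denote additional points, with fresh data of the same law.
Conditioning on a set of points means conditioning on all their data. We use
two standard facts, the Mecke formula and the Poincar\'e inequality (see
\cite{LNS} for Poisson processes with independent link variables):
\begin{gather}
\E\sum_{j\in V}f(j,V-j)=n\,\E f(y,V),\label{EqMecke}\\
\Var f(V)\leq n\,\E|f(V+z)-f(V)|^2 .\label{EqPoincare}
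\end{gather}
We need the second only when $|f|$ is at most a constant times the number of
points. It then follows from the Efron--Stein inequality, by splitting $V$ into
many independent Poisson groups and deleting one group at a time. For complex
variables, $\Var Z$ means $\E|Z-\E Z|^2$.

\subsection{The sum rule}
\label{SectSum}
We begin with a deterministic lemma. {\em Adding a point $z$ of capacity at
most $b$ changes the occupation of at most $b$ pendant links of the other
points.}

Regard each pendant link as leading to a private endpoint with no vacancy cost.
Let $\cM$ and $\cM'$ be the ground states before and after the addition. At
each point, pair as many links of $\cM\setminus\cM'$ as possible with links of
$\cM'\setminus\cM$. This splits the symmetric difference into alternating
trails, open or closed. Suppose that a trail has no link at $z$, and exchange
its links between $\cM$ and $\cM'$. Every new degree lies between the two old
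ones, so the two new configurations are admissible. The sum of their energies
is unchanged, which contradicts uniqueness. So every trail has a link at $z$,
and it ends there, because $\cM$ has no link at $z$. There are thus at most $b$
trails, each with at most one end away from $z$. A pendant link that changes
provides such an end, and the lemma follows.

Let $y^\circ$ be the point $y$ without its pendant link, and let $y^-$ be
$y^\circ$ with capacity $b-1$. The {\em cavity field} of $y$ is
\begin{equation}
g_y(V)=L(V+y^\circ)-L(V+y^-).
\end{equation}
We have $|g_y|\leq\theta/2$, since a configuration of either system becomes one
of the other by adding a vacancy, removing a vacancy, or removing a link at
$y$. Let $\sigma_y(V)=1$ if $y$ has a pendant link that is occupied in the
ground state of $V+y$, and $\sigma_y(V)=0$ otherwise. When the pendant link is
present, $L(V+y)=\min\{L(V+y^\circ),\,p_y+L(V+y^-)\}$. Hence
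\begin{equation}
\label{EqProbe}
\sigma_y(V)=\ind\{y\text{ has a pendant link}\}\,\ind\{p_y<g_y(V)\}.
\end{equation}
The field $g_y(V)$ depends neither on $p_y$ nor on the presence of that link.

Write $D_z\sigma_y=\sigma_y(V+z)-\sigma_y(V)$. The lemma and
equation~\ref{EqMecke} give
\begin{equation}
\label{EqSumSigma}
n\,\E|D_z\sigma_y|\leq b .
\end{equation}
By equation~\ref{EqProbe},
$\E|D_z\sigma_y|=(\epsilon/\theta)\,\E|g_y(V+z)-g_y(V)|$. Both relations also
hold with $z^-$ in place of $z$. So the quantity
\[
\rho_{yz}(V)=|g_y(V+z)-g_y(V)|+|g_y(V+z^-)-g_y(V)|\leq2\theta
\]
obeys the sum rule
\begin{equation}
\label{EqSumRule}
n\,\E\rho_{yz}(V)\leq2b\theta/\epsilon .
\end{equation}

From now on $x$ is an additional point whose type is prescribed, either E or
RL. Let $\partial x=\{j\in V:l_{xj}<\theta\}$, a set of mean size $\Delta$. The
mean interaction among its members is
\[
\cD=\E\sum_{j\neq j'\in\partial x}\rho_{jj'}(V-j-j')
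=n^2\,\E\left[\ind\{l_{xy}<\theta,\ l_{xz}<\theta\}\,\rho_{yz}(V)\right].
\]
Given $V+y+z$, the indicator has mean $(\chi*\chi)(X_y-X_z)/n$ if $x,y,z$ all
have type E, and mean $\Delta^2/n^2$ otherwise. Let
$A(v)=\E[\rho_{yz}\mid X_y-X_z=v]$. Then $A\leq2\theta$, and
$\|A\|_1\leq2b\theta/\epsilon$ by equation~\ref{EqSumRule}. Thus
$\|A\|_2\leq C\epsilon^{-1/2}$, and the Cauchy--Schwarz inequality gives
\begin{equation}
\label{EqD}
\cD\leq\int(\chi*\chi)A+\Delta^2\,\E\rho_{yz}\leq C\kappa\,\epsilon^{-1/2}+o(1).
\end{equation}

\subsection{Fluctuations of the cavity fields}
For a type $\tau$ and a real number $\omega$, define the stationary random
field
\[
\Psi_\tau(v)=\E\left[e^{-i\omega g_y(V)}\,\ind\{\tau_y=\tau\}\mid V,\ X_y=v\right].
\]
Our second lemma bounds its fluctuations. {\em For every bounded complex
function $c$ on $\mathbb T$,}
\begin{equation}
\label{EqVar}
\Var\int c\,\Psi_\tau\leq25\,\alpha^2\|c\|_2^2,\qquad
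\alpha=\theta|\omega|/\epsilon .
\end{equation}

To prove it, put
$w_y=-i\omega(\theta/\epsilon)e^{-i\omega p_y}c(X_y)\ind\{\tau_y=\tau\}$, so
that $|w_y|\leq\alpha|c(X_y)|$. Integrating over $p_y$ with
equation~\ref{EqProbe} shows that $\int c\,\Psi_\tau$ differs by a constant
from
\[
\Sigma_0=n\,\E[w_y\sigma_y(V)\mid V].
\]
We compare $\Sigma_0$ with $\Sigma=\sum_{j\in V}w_j\sigma_j(V-j)$, a sum over
the occupied pendant links of the ground state of $V$. By translation
invariance $D_z\sigma_y$ is independent of $X_y$. With
equation~\ref{EqSumSigma} this gives
\begin{equation}
\label{EqTwo}
n\,\E|w_y|^2\leq\alpha^2\|c\|_2^2,\qquad
n^2\,\E\left[|w_y|^2|D_z\sigma_y|\right]\leq b\,\alpha^2\|c\|_2^2 .
\end{equation}

Adding $z$ creates one new term in $\Sigma$ and changes at most $b\leq2$ old
ones. Equations~\ref{EqPoincare}, \ref{EqMecke} and~\ref{EqTwo} therefore give
\[
\Var\Sigma\leq3\left(n\,\E|w_z|^2+n^2\,\E\left[|w_y|^2|D_z\sigma_y|\right]\right)
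\leq9\alpha^2\|c\|_2^2 .
\]
Next, equation~\ref{EqMecke} yields
\begin{align*}
\E|\Sigma|^2&=n\,\E|w_y|^2\sigma_y(V)
+n^2\,\E\,w_y\bar w_z\,\sigma_y(V+z)\sigma_z(V+y),\\
\E\,\Sigma\bar\Sigma_0&=n^2\,\E\,w_y\bar w_z\,\sigma_y(V)\sigma_z(V+y),\\
\E|\Sigma_0|^2&=n^2\,\E\,w_y\bar w_z\,\sigma_y(V)\sigma_z(V).
\end{align*}
These combine into the usual isometry for Poisson stochastic integrals,
\[
\E|\Sigma-\Sigma_0|^2=n\,\E|w_y|^2\sigma_y(V)
+n^2\,\E\left[w_y\bar w_z\,D_z\sigma_y\,D_y\sigma_z\right].
\]
By the Cauchy--Schwarz inequality and equation~\ref{EqTwo}, this is at most
$3\alpha^2\|c\|_2^2$. Since $3+\sqrt3<5$, equation~\ref{EqVar} follows.

We apply the lemma to
\[
\Lambda_t=n\,P\left(l_{xy}<\theta,\ l_{xy}-g_y(V)<t\mid V+x\right),\qquad
\lambda_t=\E\Lambda_t .
\]
Given $V+y$, the length $l_{xy}$ has the same law for both types of $x$. So
{\em $\lambda_t$ does not depend on the type of $x$.} As a function of $t$,
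$\Lambda_t$ is the distribution function of a measure of total mass exactly
$\Delta$, whose Fourier transform is
\[
Z_\omega=n\,\E\left[\ind\{l_{xy}<\theta\}\,e^{i\omega(l_{xy}-g_y(V))}\mid V+x\right].
\]
Plancherel's formula gives
\begin{equation}
\label{EqPlanch}
\int\E(\Lambda_t-\lambda_t)^2\,dt
=\frac1{2\pi}\int\frac{\Var Z_\omega}{\omega^2}\,d\omega .
\end{equation}

Let $\chi_\omega=\chi e^{i\omega l}$, and split $Z_\omega$ into two parts
according to the type $\tau$ of $y$. Unless $x$ and $y$ both have type E, the
part is $(n^{-1}\int\chi_\omega)\int\Psi_\tau$. Its variance is at most
$25\alpha^2\Delta^2/n$ by equation~\ref{EqVar}. If both have type E, the part
is $(\chi_\omega*\Psi_E)(X_x)$. Put $\tilde\Psi=\Psi_E-\E\Psi_E$ and
$c=\chi_\omega*\bar\chi_\omega$, so that $|c|\leq\chi*\chi$. By stationarity
the variance of this part is
\[
\E\left[\overline{\tilde\Psi(0)}\int c\,\tilde\Psi\right]
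\leq\left(\Var\Psi_E(0)\right)^{1/2}5\alpha\kappa
\leq5\alpha\kappa\min(1,|\omega|),
\]
where we used equation~\ref{EqVar} and then $|g_y|\leq1$. We insert these
bounds in equation~\ref{EqPlanch} for $|\omega|\leq e^d$, and use
$|Z_\omega|\leq\Delta$ for $|\omega|>e^d$. The result is
\begin{equation}
\label{EqLambda}
\int\E(\Lambda_t-\lambda_t)^2\,dt\leq Cd\,\kappa/\epsilon+\Delta^2e^{-d}+o(1).
\end{equation}

\subsection{Adding one point}
Let $W_t$ be the number of $j\in\partial x$ with $l_{xj}-g_j(V-j)<t$. We first
express the energy of adding $x$ in terms of $W_t$. Outside an event of
probability at most $\epsilon(1+\Delta)$, neither $x$ nor any member of
$\partial x$ has a pendant link. In that case
\[
L(V+x)=\min_{J\subset\partial x,\ |J|\leq b}
\left\{\sum_{j\in J}l_{xj}+(b-|J|)\frac\theta2+L(V^J)\right\},
\]
where $V^J$ is $V$ with each $j\in J$ replaced by $j^-$. By definition,
$L(V^{\{j\}})=L(V)-g_j(V-j)$. For a pair, with $V'=V-j-j'$,
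\[
L(V^{\{j,j'\}})=L(V)-g_{j'}(V-j')-g_j(V'+j'^{\,-}),
\]
and the last field differs from $g_j(V-j)$ by at most $\rho_{jj'}(V')$. If we
replace $L(V^J)$ by $L(V)-\sum_{j\in J}g_j(V-j)$, the minimum selects the $b$
smallest values of $l_{xj}-g_j$, each capped at $\theta/2$. These values exceed
$-\theta/2$, so their sum is
$b\theta/2-\int_{-\theta/2}^{\theta/2}\min(W_t,b)\,dt$. Both this expression
and $L(V+x)-L(V)$ are always at most $b\theta/2$ in absolute value. Hence
\begin{equation}
\label{EqInsert}
\left|\E[L(V+x)-L(V)]-\frac{b\theta}2
+\int_{-\theta/2}^{\theta/2}\E\min(W_t,b)\,dt\right|\leq\cD+C\epsilon\Delta .
\end{equation}

We now show that $W_t$ is close in law to a Poisson variable $\Pi_t$ of mean
$\lambda_t$, using the Chen--Stein method. For every set $\mathcal A$ of
non-negative integers there is a function $\varphi$ with $|\varphi|\leq1$ such
that \cite[Lemma 1.1.1]{BHJ}
\[
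\lambda_t\varphi(k+1)-k\varphi(k)=\ind\{k\in\mathcal A\}-P(\Pi_t\in\mathcal A).
\]
Let $I_y=\ind\{l_{xy}<\theta,\ l_{xy}-g_y(V)<t\}$. Let $W^y_t$ be the number of
$j\in\partial x$ with $l_{xj}-g_j(V-j+y)<t$. Equation~\ref{EqMecke} and the
definition of $\Lambda_t$ give
\[
\E\,W_t\varphi(W_t)=n\,\E\,I_y\varphi(W_t^y+1),\qquad
\E\,\Lambda_t\varphi(W_t+1)=n\,\E\,I_y\varphi(W_t+1).
\]
Therefore
\[
|P(W_t\in\mathcal A)-P(\Pi_t\in\mathcal A)|\leq\E|\Lambda_t-\lambda_t|
+2n\,\E\left[\ind\{l_{xy}<\theta\}\,|W_t^y-W_t|\right].
\]
Since $\int|W^y_t-W_t|\,dt\leq\sum_{j\in\partial x}\rho_{jy}(V-j)$, the
integral over $t$ of the last term is at most $2\cD$.

Choose $\epsilon=\eta$. Equations~\ref{EqKappa} and~\ref{EqD} give
$\cD\lesssim\eta$. Equations~\ref{EqKappa} and~\ref{EqLambda}, with the
Cauchy--Schwarz inequality, give
$\int_{-\theta/2}^{\theta/2}\E|\Lambda_t-\lambda_t|\,dt\lesssim\eta$. As
$\min(W_t,b)$ is a sum of $b$ indicators, equation~\ref{EqInsert} becomes
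\begin{equation}
\label{EqSame}
\left|\E[L(V+x)-L(V)]-\frac{b\theta}2
+\int_{-\theta/2}^{\theta/2}\E\min(\Pi_t,b)\,dt\right|\lesssim\eta .
\end{equation}
The integral here is the same for both types of $x$.

To conclude, let $\Phi(u)=\E L(V)/n$. Differentiating with respect to the type
probability of each point and using equation~\ref{EqMecke}, we find
\[
\Phi'(u)=\E[L(V+x)\mid\tau_x=\mathrm{RL}]-\E[L(V+x)\mid\tau_x=\mathrm{E}].
\]
So $|\Phi(1)-\Phi(0)|\lesssim\eta$ by equation~\ref{EqSame}. Deleting a pendant
link changes $L$ by at most $\theta$, so deleting them all changes $\Phi$ by at
most $\theta\eta$. At $u=0$ we are then left with the Euclidean problem. At
$u=1$ we are left with a Poisson number of points and independent lengths, with
$P(l_{ij}<r)=r^d/n$ for $r\leq\theta$. This can be coupled to the model of
section~\ref{SectRL} by altering $o(n)$ points and short links on average. Each
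alteration changes $L$ by at most $\theta$, so the mean energy per point tends
to $\cE^{RL}_\theta$. This proves equation~\ref{EqCompare}.\hfill$\square$

\section{Removing the dilution in the Euclidean models}
\label{AppC}
We prove that $|\cE^E-\cE^{RL}|\lesssim\eta$. All points are now Euclidean and
there are no pendant links. Take $\theta^d=d^4$ and $\theta'^{\,d}=d^3$. By
equations~\ref{EqTail} and~\ref{EqCompare}, the ground state energies on the
torus satisfy
\begin{equation}
\label{EqBoth}
|\E L_\theta/n-\cE^{RL}|\lesssim\eta,\qquad
|\E L_{\theta'}/n-\cE^{RL}|\lesssim\eta .
\end{equation}
An optimal matching or tour in the cube is a configuration on the torus with no
greater length and with $o(n)$ vacancies on average. Hence
$\cE^{RL}-\cE^E\lesssim\eta$.

For the other direction, we start from a configuration $\cM$ of links shorter
than $\theta$, none of which crosses the boundary of the cube, such that
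\begin{equation}
\label{EqNear}
\E H_\theta(\cM)-\E L_\theta\lesssim\eta n .
\end{equation}
It is enough to complete $\cM$ to a solution at a mean extra length
$\lesssim\eta n$. The boundary condition is harmless, because the mean number
of points within distance $\theta$ of the boundary is $o(n)$. Deleting from any
configuration the links that cross the boundary thus costs $o(n)$.

Such an $\cM$ has few vacancies. Indeed equation~\ref{EqH} gives
$(\theta-\theta')U/2\leq H_\theta(\cM)-L_{\theta'}$, and
$\theta-\theta'\geq1/d$. So by equations~\ref{EqBoth} and~\ref{EqNear},
\begin{equation}
\label{EqVac}
\E U\lesssim\eta n .
\end{equation}

\subsection{The MMP}
Divide the cube into $s^d$ equal cells, with $s=\lceil(\eta n)^{1/d}\rceil$.
Their side is $R/s\leq(B_d/\eta)^{1/d}\leq C$. Given any $m$ points, we can run
through the centers of the cells, always moving to an adjacent cell, and visit
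each point from the center of its own cell. The $m$ points therefore lie on a
closed tour of length at most
\begin{equation}
\label{EqTour}
\sqrt d\left[(m+s^d)R/s+R\right]\leq C\sqrt d\,(m+\eta n)+o(n).
\end{equation}
Let $\cM$ be the ground state on the torus with its boundary links deleted.
Pair its vacant points consecutively along such a tour. By
equation~\ref{EqVac}, the mean extra length is $\lesssim\eta n$.

\subsection{The MBMP}
Here we must exclude the possibility that the vacant points of the two colors
gather in different regions. Let $\cM$ be the diluted ground state in the cube
with open boundaries, which satisfies equation~\ref{EqNear}. For a region $Q$,
let $\nu(Q)$ be the difference between the numbers of vacant points of the two
colors in $Q$. By symmetry $\E\nu(Q)=0$.

The trail argument of section~\ref{SectSum}, with $b=1$, shows that adding a
point changes the set of vacant points by one element. For any partition of the
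cube, equation~\ref{EqPoincare} then gives $\sum_Q\Var\nu(Q)\leq n$. For the
partition into $2^{kd}$ cubes of side $2^{-k}R$, it follows that
\[
\E\sum_Q|\nu(Q)|\leq(2^{kd}n)^{1/2}.
\]

We now apply the dyadic construction of \cite{HBM,BM02} to the vacant points.
Let $K$ be the largest integer with $2^{Kd}\leq\eta^2n$. Then
$2^{-K}R\leq2(B_d/\eta^2)^{1/d}\leq C$. Match as many vacant points as possible
within each cube of level $K$, then within each cube of level $K-1$, and so on
down to level $0$. A cube $Q$ of level $k$ passes $|\nu(Q)|$ points to its
parent, whose diameter is $2^{1-k}R\sqrt d$. At the end only the global surplus
of one color remains. The mean extra length is at most
\[
\sqrt d\,R\left[2^{-K}\E U+\sum_{k=1}^K2^{-k}(2^{kd}n)^{1/2}\right]
\leq C\sqrt d\,(\E U+\eta n)\lesssim\eta n,
\]
since for $d\geq4$ the sum is at most twice its last term.

\subsection{The TSP}
A configuration now consists of paths and cycles, and we need one with few
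points on cycles. Lower the capacity of each point to $1$, independently with
probability $\eta$, and let $\cM_0$ be the ground state of this modified system
on the torus. Changing a capacity by one changes the ground state energy by at
most $\theta/2$, and restoring it adds one vacancy. So $\cM_0$, viewed as a
configuration of the original system, satisfies equation~\ref{EqNear}.

Add two points $y,z$ of capacity $1$ to the modified system, with
$X_y-X_z=v$. Let $J(v)$ be the probability that they are the two ends of one
path in the resulting ground state. A path starting at $y$ has only one other
end, so equation~\ref{EqMecke} gives $\eta\|J\|_1\leq1$. Since $J\leq1$, we get
$\|J\|_2\leq\eta^{-1/2}$.

Suppose that a point lies on a cycle of $\cM_0$, between $y$ and $z$. Remove it
together with its two links, and lower the capacities of $y$ and $z$ to $1$.
What remains is the ground state of the new system, because any improvement
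would also improve $\cM_0$. In it, $y$ and $z$ are the ends of one path.
Applying equation~\ref{EqMecke} to the three points, we see that the mean
number of points on cycles is at most
\[
n\int(\chi*\chi)J\leq n\kappa\,\eta^{-1/2}\lesssim\eta n .
\]

Let $\cM$ be $\cM_0$ with its boundary links deleted. Mark every point that has
a vacancy or lies on a cycle. Each component of $\cM$ contains a marked point,
and each point of odd degree is marked. By equations~\ref{EqVac}
and~\ref{EqTour}, the marked points lie on a tour $T$ of mean length
$\lesssim\eta n$. As in the algorithm of Christofides \cite{Christofides}, add
to $\cM$ the tour $T$ and a pairing, along $T$, of the points of odd degree.
The resulting multigraph is connected and all its degrees are even, so it has
an Euler circuit. Skipping repeated points turns this circuit into a tour of
all the points, whose length exceeds that of $\cM$ by at most twice the length
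of $T$.

In all three cases we have $\cE^E-\cE^{RL}\lesssim\eta$, and
equation~\ref{EqMain} is proven.\hfill$\square$

\end{document}
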